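\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathrm{Gr}}
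\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[The Sakellaridis-Venkatesh problem]{Fargues-Scholze correspondence and the Sakellaridis-Venkatesh problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11S37, 14M27}

\begin{abstract}
A representation of a $p$-adic group $G$ which occurs on a homogeneous space $X=G/H$ is expected to have a Langlands parameter that factors through a dual group of $X$. We prove this for the semisimple parameters of Fargues and Scholze, for all connected reductive groups $H\subset G$, all irreducible smooth representations and all $p$. For spherical $X$ the dual group is that of Gaitsgory and Nadler, and we obtain a semisimple form of the conjecture of Sakellaridis and Venkatesh. For Galois pairs we obtain the semisimple form of the base change assertion in Prasad's conjecture, for every reductive group. The proof uses the affine Grassmannian of $H$ to extend a period to all Hecke translates of a representation.
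\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The conjectures of Gan, Gross and Prasad \cite{GGP} describe branching laws for classical groups by means of Langlands parameters. Sakellaridis and Venkatesh \cite{SV} placed them in a general setting: the representations which occur on a spherical variety $X$ should have parameters that factor through a dual group attached to $X$. Prasad \cite{P} made a finer conjecture for Galois pairs. Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} recast the condition as the existence of a fixed point on a dual Hamiltonian variety. The prediction is known for unramified representations \cite{S} and for particular families of varieties. These include linear periods \cite{M}, many varieties of low rank \cite{GG}, and, for discrete $L$-packets, Galois pairs of classical groups \cite{BW}. We know of no earlier result which covers ramified representations on a general spherical variety.

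Over a finite field, the parameter of a representation is the semisimple class which labels its Lusztig series. Wang \cite{W1} showed that Bessel multiplicities factor according to the eigenvalues of this class, and in \cite{W2} related the result to the duality of \cite{BZSV}. Using a formula of Reeder \cite{R}, Wang first computes the periods of all Deligne-Lusztig characters, and only then passes to irreducible representations.

Our aim is to prove the prediction of \cite{SV} for the $p$-adic counterpart of Lusztig series, namely the fibres of the Fargues-Scholze correspondence. Hecke operators take the place of Deligne-Lusztig induction, and we treat the periods of all Hecke translates together.

\subsection{Parameters of $p$-adic reductive groups}

Let $F$ be a finite extension of $\bb{Q}_p$ with residue field $\bb{F}_q$ and Weil group $W_F$. Fix a prime $\ell\ne p$, put $k=\overline{\bb{Q}}_\ell$, and fix an isomorphism $k\cong\bb{C}$. This determines $\sqrt q\in k$. We write $|w|$ for the scalar by which $w\in W_F$ acts on $k(1)$.

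Let $G$ be a connected reductive group over $F$, with dual group $\hG$ over $k$ and $L$-group ${}^LG=\hG\rtimes W_F$. Let $2\rho:\Gm\to\hT\subset\hG$ be the sum of the positive roots of $G$. To an irreducible smooth representation $\pi$ of $G(F)$, Fargues and Scholze \cite{FS} attach a conjugacy class of semisimple parameters
\[
\varphi_\pi:W_F\to{}^LG .
\]
For $\mathrm{GL}_n$ it is the semisimplification of the usual parameter.

Let $H\subset G$ be a connected reductive subgroup over $F$, and put $X=G/H$. We say that $\pi$ is \emph{$X$-distinguished} if
\[
\Ext^i_{G(F)}\big(\pi,C^\infty(X(F))\big)\ne0\quad\text{for some }i\ge0.
\]
This holds in particular if $\Hom_{H(F)}(\pi,k)\neq0$.

The cohomology of the affine Grassmannian of $H$, with coefficients in the Satake sheaves of $G$, defines a graded commutative algebra $\cR$ with an action of ${}^LG$. Its spectrum has a unique closed $\hG\times\Gm$-orbit. We denote by
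\[
\hG_X\subset\hG\quad\text{and}\quad{}^LX\subset{}^LG
\]
the stabilizers of a point of this orbit (Definition \ref{defLX}). The group $\hG_X$ is reductive and depends only on the pair $(G,H)$ over $\overline F$. The group ${}^LX$ is an extension of $W_F$ by $\hG_X$.

\subsection{The main result}

\begin{theorem}\label{main1}
Let $H\subset G$ be connected reductive groups over $F$, and let $\pi$ be an irreducible smooth $X$-distinguished representation of $G(F)$. Then a $\hG$-conjugate of $\varphi_\pi$ takes values in ${}^LX$.
\end{theorem}

The remaining theorems identify ${}^LX$. Suppose first that $X$ is spherical. Let $\hA_X\subset\hT$ be the torus generated by the weights of the Borel eigenfunctions on $X$, viewed as cocharacters of $\hT$. Let $L$ be the Levi factor of the parabolic subgroup which stabilizes the open Borel orbit, and let $2\rho_L$ be the sum of its positive roots.

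\begin{theorem}\label{main2}
Assume that $X$ is spherical.

(i) The group $\hG_X$ is conjugate to the dual group of Gaitsgory and Nadler \cite{GN}.

(ii) Assume also that $G$ and $H$ are split. Then $\hG_X$ can be chosen to have maximal torus $\hA_X$ and to commute with $2\rho_L$. For every irreducible $X$-distinguished $\pi$ there is a homomorphism $\phi:W_F\to\hG_X$ such that, up to conjugacy,
\[
\varphi_\pi(w)=\phi(w)\cdot2\rho_L(|w|^{1/2}).
\]
\end{theorem}

Part (ii) says that $\varphi_\pi$ is the semisimple parameter attached to an Arthur parameter of the shape predicted in \cite[Conjecture 16.2.2]{SV}, without the boundedness condition. For symmetric spaces the group of \cite{GN} is the one computed by Nadler \cite{N}. For instance, it has type $F_4$ for $E_6/A_5A_1$ and for $E_8/E_7A_1$.

There is a second class of pairs, not necessarily split or spherical, for which we compute ${}^LX$ directly. For a geometric cocharacter $\lambda$ of $G$, put $d_G(\lambda)=\sum_{\alpha>0}|\langle\alpha,\lambda\rangle|$. This is the dimension of the Schubert cell $\Gr_G^\lambda$. The intersection cohomology of its closure is the irreducible representation $V(\lambda)$ of $\hG$ with extremal weight $\lambda$. We call $(G,H)$ \emph{tempered} if
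\[
2d_H(\lambda)\le d_G(\lambda)
\]
for all geometric cocharacters $\lambda$ of $H$. Over $\bb{C}$ this is the criterion of Benoist and Kobayashi \cite{BK} for $L^2(X)$ to be tempered. An $H$-dominant $\lambda$ for which equality holds is called \emph{critical}. For such $\lambda$, the closure of $\Gr_H^\lambda$ is a cycle of middle dimension and has a class $[\Gr_H^\lambda]\in V(\lambda)^*$.

\begin{theorem}\label{main3}
Assume that $(G,H)$ is tempered. Then we may take $\hG_X$ to be the common stabilizer of the classes $[\Gr^\lambda_H]$ with $\lambda$ critical, and
\[
{}^LX=\hG_X\rtimes W_F,\qquad \cO(\hG/\hG_X)\cong\bigoplus_{\lambda\text{ critical}}V(\lambda).
\]
\end{theorem}

Galois pairs are tempered. Let $E/F$ be a quadratic extension and let $H$ be any connected reductive group over $F$. Following \cite{P}, let $\omega_H$ be the quadratic character of $H(F)$ attached to the cocycle $W_F\to Z(\hH)$ which equals $1$ on $W_E$ and $2\rho(-1)$ elsewhere. Let ${}^LH^{\mathrm{op}}$ be obtained from ${}^LH$ by composing the action of each $w\notin W_E$ with the pinned Chevalley involution.

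\begin{theorem}\label{main4}
Let $\pi$ be an irreducible smooth representation of $H(E)$ with $\Hom_{H(F)}(\pi,\omega_H)\ne0$. Then $\varphi_\pi:W_E\to\hH\rtimes W_E$ extends to a parameter $W_F\to{}^LH^{\mathrm{op}}$.
\end{theorem}

These theorems do not give the full conjectures of \cite{SV} and \cite{P}. They say nothing about the monodromy operator, which $\varphi_\pi$ does not record. They give a necessary condition for distinction, and no multiplicity formula. Also, the group of \cite{GN} is expected to be the image of the combinatorial dual group of \cite{SV,KS}, and we do not prove this in general.

Several ideas come from earlier work. The algebra $\cR$ is an instance of a construction of Braverman, Finkelberg and Nakajima \cite{BFN}. It is the Plancherel algebra of \cite{BZSV}, where its action on period sheaves over a global curve is also described. The passage from Hecke operators to a universal parameter in Section \ref{sec6} is due to Drinfeld; see \cite{LZ}. The principle that periods give Galois invariant cycle classes goes back to Harder, Langlands and Rapoport \cite{HLR}. Section \ref{sec3} uses the localization methods of \cite{G,BF,YZ}.

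The plan is the following. Sections \ref{sec2} and \ref{sec3} deal with invariant theory and with equivariant cohomology of affine Grassmannians. Section \ref{sec4} lists what we use from \cite{FS}. We construct ${}^LX$ in Section \ref{sec5} and prove Theorem \ref{main1} in Section \ref{sec6}. Theorems \ref{main2} and \ref{main3} are proved in Section \ref{sec7}, and Theorem \ref{main4} in Section \ref{sec8}.

\section{Preliminaries}\label{sec2}

\subsection{Invariant theory}

Let $\bb{G}$ be a reductive group over $k$, possibly disconnected.

\begin{lemma}\label{luna}
Let $\bb{G}$ act rationally on a reduced commutative $k$-algebra $\cR$ of countable dimension, with $\cR^{\bb{G}^\circ}=k$. Then $\cR$ has a largest proper $\bb{G}^\circ$-stable ideal $\fm$. The scheme $Y=\Spec\cR/\fm$ is a homogeneous space of $\bb{G}^\circ$ with reductive stabilizers. The map $\cR\to\cO(Y)$ has a $\bb{G}$-equivariant section which is an algebra homomorphism.
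\end{lemma}

\begin{proof}
A stable ideal is proper if and only if it contains no nonzero invariant. By complete reducibility this property is preserved by sums. So $\fm$ exists, and by uniqueness it is $\bb{G}$-stable.

Since $k$ is uncountable, $Y$ has a $k$-point $y$. Let $S\subset\bb{G}^\circ$ be its stabilizer. By the maximality of $\fm$, the orbit map $\bb{G}^\circ/S\to Y$ is injective on functions. Choose a finitely generated stable subalgebra $B\subset\cO(Y)$ such that the image of $y$ in $\Spec B$ has stabilizer $S$. The orbit of this image is open and dense in $\Spec B$. The ideal of its complement is stable and nonzero, so it generates the unit ideal of $\cO(Y)$. We obtain a morphism $Y\to\bb{G}^\circ/S$ of which the orbit map is a section. The orbit map is therefore a closed immersion, hence an isomorphism. The group $S$ is reductive by Matsushima's criterion.

Finally, choose a finitely generated $\bb{G}$-stable subalgebra $\cR'\subset\cR$ which maps onto $\cO(Y)$. The variety $\Spec\cR'$ has only constant invariants, and $Y$ is its closed orbit. By Luna's slice theorem \cite[III.1]{Lu}, it has an equivariant retraction onto $Y$.
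\end{proof}

\begin{lemma}\label{vinberg}
Let $Y$ be an affine $\bb{G}$-variety on which $\bb{G}^\circ$ is transitive. Let $\mathcal{Z}\subset\bb{G}^n$ be the set of tuples having a common fixed point in $Y$. Let $g\in\bb{G}^n$ generate a subgroup with reductive Zariski closure. If every $\bb{G}^\circ$-invariant regular function on $\bb{G}^n$ which vanishes on $\mathcal{Z}$ also vanishes at $g$, then $g\in\mathcal{Z}$.
\end{lemma}

\begin{proof}
Let $\bb{S}\subset\bb{G}$ be the stabilizer of a point. It is reductive, and $\mathcal{Z}$ is the union of the $\bb{G}^\circ$-conjugates of $\bb{S}^n$. By Vinberg's theorem \cite{V}, the map $\bb{S}^n/\!/\bb{S}\to\bb{G}^n/\!/\bb{G}$ is finite. Hence so is $\bb{S}^n/\!/\bb{S}^\circ\to\bb{G}^n/\!/\bb{G}^\circ$. Its image is closed and therefore contains the image of $g$. Choose a tuple $g'\in\bb{S}^n$ with closed $\bb{S}^\circ$-orbit and with the same image as $g$. By Richardson's theorem \cite{Ri}, a tuple has a closed orbit exactly when it generates a subgroup with reductive closure. So $g$ and $g'$ both have closed $\bb{G}^\circ$-orbits, and these orbits coincide.
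\end{proof}

\subsection{Affine Grassmannians}\label{sec2.2}

Fix maximal tori $T_H\subset T$ of $H\subset G$ over $F$. If $G$ and $H$ are split, we take $T$ split. Let $F'$ be the splitting field of $T$, and put $Q=\mathrm{Gal}(F'/F)$. Write
\[
\sA=H^*_T(\mathrm{pt}),\qquad \sA_H=H^*_{T_H}(\mathrm{pt}).
\]

Put $\Lambda=\bb{Z}_\ell[\sqrt q]$. For a small v-stack $\mathcal{Y}$, let $D(\mathcal{Y})$ be the category obtained from $\varprojlim_n D_{\text{\'et}}(\mathcal{Y},\Lambda/\ell^n)$ by tensoring the Hom groups with $k$ and adding direct summands. We write $\Hom^*(A,B)=\bigoplus_n\Hom(A,B[n])$.

Let $C$ be the completion of $\overline F$. Let $\Hk_G=L^+G\backslash LG/L^+G$ be the local Hecke stack of \cite[Chapter VI]{FS} over $\Spd C$. It has two projections $p_1,p_2$ to $BL^+G$, and we identify the fibre of $p_2$ with the affine Grassmannian $\Gr_G$. All these objects descend to $\Div^1=\Spd C/W_F$.

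The geometric Satake equivalence \cite[Theorem VI.11.1]{FS} attaches to $V\in\Rep(\hG)$ a perverse sheaf $S_V$ on $\Hk_G$. We have $H^*(\Gr_G,S_V)=V$, with the grading given by $2\rho$. If $V\in\Rep(\hG\rtimes Q)$, then $S_V$ descends to $\Div^1$, and
\begin{equation}\label{galois}
w\in W_F\text{ acts on }H^*(\Gr_G,S_V)=V\text{ by }2\rho(|w|^{-1/2})\rtimes w .
\end{equation}
Let $K_V$ be the $*$-pullback of $S_V$ to $\Hk_H$. It is supported on finitely many Schubert cells.

We call this the \emph{$p$-adic setting}. An embedding $\overline F\subset\bb{C}$ gives a pair of complex groups, with their classical affine Grassmannians and sheaves $S_V$, $K_V$. We call this the \emph{complex setting}.

By \cite[Corollary VI.6.7]{FS}, complexes on $\Hk_G$ with bounded support and perfect stalks correspond to constructible complexes on the Witt vector Hecke stack of \cite{Z}. The correspondence passes through universally locally acyclic sheaves over $\Spd\cO_C$. So it respects equivariant cohomology, convolution, and restriction to the Grassmannians of Levi subgroups. We apply it to $G$ and to $H$ separately. The following standard facts thus hold in both settings.
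\begin{itemize}
\item[(a)] For irreducible $V$, the stalks of $S_V$ lie in degrees of one parity. Their Poincar\'e polynomials are the same in the two settings \cite[Section 2]{Z}.

\item[(b)] The Grassmannians are paved by affine cells. So by (a), the modules $H^*_G(\Gr_G,S_V)$ and $H^*_H(\Gr_H,K_V)$ are free over the equivariant cohomology of a point, and their formation commutes with passing to a subgroup. The same holds for torus equivariant stalks. All graded ranks are the same in the two settings.

\item[(c)] Let $\fp\subset\sA_H$ be a prime ideal, and let $H'\supset T_H$ be the Levi subgroup whose roots are the roots of $H$ lying in $\fp$. By the localization theorem, the restriction map
\[
H^*_{T_H}(\Gr_H,K_V)\to H^*_{T_H}(\Gr_{H'},K_V)
\]
becomes an isomorphism at $\fp$. The same holds for $G$ and $S_V$.

\item[(d)] The two actions of $H_H^*(\mathrm{pt})$ on $H^*_H(\Gr_H,K_V)$, through $p_1$ and through $p_2$, coincide. Indeed, they coincide at the $T_H$-fixed points, and restriction to these points is injective by (b) and (c). The same holds for $G$ and $S_V$.
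\end{itemize}

\section{Remarks on equivariant cohomology}\label{sec3}

The purpose of this section is to show that restriction from $\Gr_G$ to $\Gr_H$ is given by the same linear algebra in both settings.

\subsection{The Grassmannian of $G$}

Put $\sH(V)=H^*_T(\Gr_G,S_V)$. Let $\sH_\lambda(V)$ be the $T$-equivariant stalk of $S_V$ at the fixed point $\lambda\in X_*(T)$. By (c),
\begin{equation}\label{loc}
\sH(V)\otimes\Frac\sA=\bigoplus_\lambda\sH_\lambda(V)\otimes\Frac\sA .
\end{equation}

A class in $H^*_G(\Gr_G,S_V)$ is a class on $\Hk_G$. We may pull back two such classes $x,x'$ to the convolution stack and take their cup product $x\boxtimes x'$. By (b) and (d), this gives an isomorphism
\begin{equation}\label{kun}
\sH(V)\otimes_\sA\sH(V')\cong\sH(V\otimes V').
\end{equation}

Fix a faithful representation of the split form of $G$. It gives an ample equivariant determinant line bundle on the complex Grassmannian, and by \cite{BS} on the Witt vector Grassmannian. Let $\xi$ be the operator of cup product with its equivariant Chern class. On $\sH_\lambda(V)$ it acts by an element $\kappa(\lambda)\in\sA$ of degree $2$, where $\kappa:X_*(T)\to X^*(T)$ is, up to a fixed sign, the trace form of the representation. In particular $\kappa$ is definite. We view $\kappa$ as an element of $\mathrm{Lie}(\hT)\otimes\sA$.

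\begin{lemma}\label{kostant}
In both settings there is a graded monoidal isomorphism $\sH(V)\cong V\otimes\sA$ under which $\xi=\kappa+e$. Here $e\in\mathrm{Lie}(\hG)$ is a sum of nonzero vectors, one from each simple root space.
\end{lemma}

\begin{proof}
We recall the argument of \cite{YZ}, which applies in both settings. The product $x\boxtimes x'$ also makes sense when the two modifications are made at two independent points. For distinct points it is the external product. The equivariant cohomology sheaves of the fusion product are local systems on the space of pairs of points. So \eqref{kun} is the monoidal structure given by fusion, and it is symmetric for the Satake commutativity constraint, which absorbs the Koszul sign; compare \cite{Ba}.

The filtration of $\sH(V)$ by semi-infinite orbits is compatible with fusion. Its graded pieces are $V_\lambda\otimes\sA$, where $V_\lambda$ is the weight space. The monoidal splittings of this filtration form a $\Gm$-equivariant torsor over $\Spec\sA$ under the maximal unipotent subgroup $\widehat U$ of $\hG$. Such a torsor has an equivariant section, and this gives the isomorphism.

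The decomposition \eqref{loc} is compatible with \eqref{kun}, and $\kappa(\lambda)$ is additive in $\lambda$. So $\xi$ is a derivation of the tensor functor $\sH$. It preserves the filtration and acts by $\kappa$ on the graded pieces. Thus $e=\xi-\kappa$ lies in $\mathrm{Lie}(\widehat U)\otimes\sA$. Since $e$ has degree $2$, it is constant and lies in the sum of the simple root spaces. By the hard Lefschetz theorem, $e$ and $2\rho$ belong to an $\mathfrak{sl}_2$-triple. Hence $e$ is principal.
\end{proof}

All such elements $e$ are conjugate under $\hT$. We identify the dual groups of the two settings so that the two elements $e$ agree.

\subsection{Restriction to the Grassmannian of $H$}

Let $E(V)$ be the $\sA_H$-dual of $H^*_{T_H}(\Gr_H,K_V)$. The transpose of the restriction map is a graded map
\begin{equation}\label{emb}
E(V)\to V^*\otimes\sA_H .
\end{equation}

\begin{proposition}\label{compare}
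The map \eqref{emb} is injective, and its image is the same in the two settings.
\end{proposition}

\begin{proof}
Let $N_\lambda\subset V^*\otimes\sA$ be the kernel of ${}^t\xi-\kappa(\lambda)$. By Lemma \ref{kostant} it is the same in both settings. By \eqref{loc}, the dual of $\sH_\lambda(V)$ is a submodule of $N_\lambda$ of full rank. In the complex setting the map $\sH(V)\to\sH_\lambda(V)$ is surjective \cite{G}. There the dual of $\sH_\lambda(V)$ is a direct summand of $V^*\otimes\sA$, so it equals $N_\lambda$. By (b) the graded ranks agree, and the equality holds in the $p$-adic setting too.

By (c), we have
\[
E(V)\otimes\Frac\sA_H=\bigoplus_{\lambda\in X_*(T_H)}N_\lambda\otimes_\sA\Frac\sA_H .
\]
Each term embeds in $V^*\otimes\Frac\sA_H$, because $N_\lambda$ is a direct summand. The terms lie in different eigenspaces of ${}^t\xi$, because $\kappa$ is definite on $X_*(T_H)$. This proves injectivity.

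Now let $\fp\subset\sA_H$ have height one. The Levi subgroup $H'$ of (c) has semisimple rank at most one. For a connected component $c$ of $\Gr_{H'}$, put
\[
N_{c,\fp}=(V^*\otimes\sA_{H,\fp})\cap\sum_{\lambda\in c}N_\lambda\otimes_\sA\Frac\sA_H .
\]
This module is the same in both settings. By (c), the module $E(V)_\fp$ is the direct sum of the duals of the modules $H^*_{T_H}(c,K_V)_\fp$. The summand indexed by $c$ is a submodule of $N_{c,\fp}$ of full rank. Therefore
\begin{equation}\label{incl}
E(V)_\fp\subset\bigoplus_cN_{c,\fp}.
\end{equation}

We claim that \eqref{incl} is an equality in the complex setting. It suffices to show that $V\otimes\sA_H\to H^*_{T_H}(c,K_V)$ is surjective. By Nakayama's lemma we may forget the torus action. If $c$ is a point, this is the surjectivity used above. Otherwise $c$ has one cell $c_n$ in each dimension $n$. By parity, $H^*(c,K_V)$ has a filtration whose graded pieces are the tensor products of $H_c^{2n}(c_n)$ with the stalk of $K_V$ along $c_n$. Let $\eta$ be an ample class on $\Gr_G$ and let $v\in V$. The class $\eta^n$ vanishes on the cells of dimension less than $n$, and its component in $H^{2n}_c(c_n)$ is nonzero. So $\eta^nv$ lies in the $n$th step of the filtration, and its leading term is a nonzero multiple of the stalk of $v$. Since $V$ maps onto every stalk, the claim follows.

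A free module is the intersection of its localizations at the primes of height one. So the $p$-adic module $E(V)$ is contained in the complex one. They have the same graded rank by (b), hence they are equal.
\end{proof}

\section{Fargues-Scholze correspondence}\label{sec4}

We state the results of \cite{FS} that will be needed.

\subsection{Hecke operators}

Let $\Bun_G$ be the stack of $G$-bundles on the Fargues-Fontaine curve. Its semistable locus is open, and is the disjoint union of the classifying stacks of the groups $G_b(F)$ with $b$ basic \cite[Theorem III.4.5]{FS}. The trivial bundle gives $\Bun_G^1=BG(F)$. Pullback is an equivalence $D(\Bun_G)\cong D(\Bun_G\times\Spd C)$ by \cite[Corollary V.2.3]{FS}. So a complex $K$ on $\Hk_G$ with bounded support defines an endofunctor
\[
T_K(A)=p_{2*}(p_1^*A\otimes K)
\]
of $D(\Bun_G)$, where $p_1,p_2$ are now the projections from the global Hecke stack. The map $p_2$ is proper on the support of $K$. We put $T_V=T_{S_V}$, so that $T_{V\otimes V'}=T_VT_{V'}$.

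For $V\in\Rep(\hG\rtimes Q)$, descent to $\Div^1$ gives an action $\gamma_V$ of $W_F$ on the functor $T_V$, natural in $V$. Write $*$ for horizontal composition. The construction of Hecke operators with several legs \cite[Section IX.2]{FS} gives the following.

\begin{proposition}\label{hecke}
(i) We have $\gamma_{V\otimes V'}(w)=\gamma_V(w)*\gamma_{V'}(w)$.

(ii) The commutativity constraint $T_VT_{V'}\cong T_{V'}T_V$ carries $\gamma_V(w)*\gamma_{V'}(w')$ to $\gamma_{V'}(w')*\gamma_V(w)$.

(iii) If $\hG$ acts trivially on $V$, then $T_V=V\otimes-$ and $\gamma_V$ is the given action on $V$.
\end{proposition}

\subsection{Excursion operators}\label{sec4.2}

Let $\psi$ be a regular function on $(\hG\rtimes Q)^n$ which is invariant under conjugation by $\hG$. It is a sum of functions of the form
\[
(g_1,\dots,g_n)\mapsto\beta\circ(1\otimes g_1\otimes\cdots\otimes g_n)\circ\alpha,
\]
where $V_i\in\Rep(\hG\rtimes Q)$, and $\alpha:k\to V_0\otimes\cdots\otimes V_n$ and $\beta:V_0\otimes\cdots\otimes V_n\to k$ are $\hG$-equivariant. For $\underline w\in W_F^n$, the excursion operator $z(\psi,\underline w)$ is the corresponding sum of the endomorphisms
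\[
T_\beta\circ\big(1*\gamma_{V_1}(w_1)*\cdots*\gamma_{V_n}(w_n)\big)\circ T_\alpha
\]
of the identity functor. The construction is compatible with change of coefficients, and it gives an element of the Bernstein centre of $G(F)$. The parameter $\varphi_\pi$ is characterized by
\begin{equation}\label{exc}
z(\psi,\underline w)|_\pi=\psi\big(\varphi_\pi(w_1),\dots,\varphi_\pi(w_n)\big);
\end{equation}
see \cite[Sections VIII.4, IX.4 and IX.5]{FS}. In $\hG\rtimes Q$, it has finite image on inertia and sends Frobenius to a semisimple element.

By \cite[Theorem I.9.6]{FS}, the map $\pi\mapsto\varphi_\pi$ is given by class field theory for tori. It is compatible with parabolic induction, twisting by characters, Weil restriction, and homomorphisms which induce an isomorphism of adjoint groups.

\section{The $L$-group of a homogeneous space}\label{sec5}

Define an endofunctor of $D(BL^+H)$ by
\[
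t_V(B)=p_{2*}(p_1^*B\otimes K_V).
\]
Restriction from chains of modifications of $G$-bundles to chains of modifications of $H$-bundles gives a map from $K_{V\otimes V'}$ to the convolution of $K_V$ and $K_{V'}$. We obtain associative maps $t_{V\otimes V'}\to t_Vt_{V'}$. Put
\[
R^n(V)=\Hom(t_Vk,k[n]),\qquad R(V)=\bigoplus_nR^n(V).
\]
For $a\in R(V)$ and $b\in R(V')$, let $ab\in R(V\otimes V')$ be the composite
\[
t_{V\otimes V'}k\to t_Vt_{V'}k\xrightarrow{t_V(b)}t_Vk\xrightarrow{a}k ,
\]
with shifts omitted. Since $\Rep(\hG)$ is semisimple, there is a unique graded associative algebra $\cR=\bigoplus_n\cR^n$ with a rational action of $\hG$ such that
\[
R(V)=\Hom_{\hG}(V,\cR),
\]
compatibly with products. Transport of structure by $W_F$ extends the action of $\hG$ to an action of ${}^LG$. We let $z\in\Gm$ act on $\cR^n$ by $z^n$.

\begin{proposition}\label{algebra}
(i) The algebra $\cR$ is commutative and reduced, and $\cR^{\hG}=H^*_H(\mathrm{pt})$.

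(ii) The actions on $\cR$ come from an action of the reductive group
\[
\bb{G}=(\hG\rtimes Q)\times\Gm,
\]
through the homomorphism ${}^LG\to\bb{G}$ given by $g\rtimes w\mapsto(g\rtimes w,|w|^{-1/2})$.
\end{proposition}

\begin{proof}
By (b) of subsection \ref{sec2.2}, the complex $t_Vk$ is a finite direct sum of shifts of $k$. So $R(V)$ is the dual of $H_H^*(\Gr_H,K_V)$ over $H^*_H(\mathrm{pt})$, and
\[
E(V)=R(V)\otimes_{H^*_H(\mathrm{pt})}\sA_H .
\]
Proposition \ref{compare} therefore gives an embedding of $\hG$-modules
\begin{equation}\label{Remb}
\cR\hookrightarrow\cO(\hG)\otimes\sA_H .
\end{equation}
We check that it is multiplicative. Let $x\in H^*_G(\Gr_G,S_V)$ and $x'\in H_G^*(\Gr_G,S_{V'})$. Their restrictions are morphisms $x:k\to t_Vk$ and $x':k\to t_{V'}k$. The value of $ab$ on $x\boxtimes x'$ is $a\circ t_V(b\circ x')\circ x$. By (d) this equals $(a\circ x)(b\circ x')$. Since the isomorphism of Lemma \ref{kostant} is monoidal, \eqref{Remb} is an algebra homomorphism. Together with $R(k)=H^*_H(\mathrm{pt})$, this proves (i).

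The decomposition \eqref{loc} splits the semi-infinite filtration over $\Frac\sA$, and it is $W_{F'}$-equivariant. So by \eqref{galois}, an element $w\in W_{F'}$ acts on the part of degree $n$ of $\sH(V)$ by $|w|^{-n/2}$. By the injectivity of \eqref{emb}, it acts on $\cR^n$ by the same scalar. This proves (ii).
\end{proof}

We have $\cR^{\bb{G}^\circ}=k$, so Lemma \ref{luna} applies. Let $\fm$ and $Y=\Spec\cR/\fm$ be as in that lemma. The elements of positive degree in $\cR^{\hG}$ generate a proper stable ideal of $\cR$. Hence $\cO(Y)^{\hG}=k$. The $\hG$-orbits in $Y$ are all closed, since $\Gm$ permutes them transitively. So $\hG$ is transitive on $Y$.

\begin{definition}\label{defLX}
Choose a point $y\in Y$. We denote its stabilizers in $\hG$ and in ${}^LG$ by $\hG_X$ and ${}^LX$.
\end{definition}

The algebra $\cR$ and the $\hG\times\Gm$-variety $Y$ are defined in the complex setting in the same way.

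\begin{lemma}\label{sameY}
The $\hG\times\Gm$-variety $Y$ is the same in the two settings.
\end{lemma}

\begin{proof}
Compose \eqref{Remb} with the augmentation $\sA_H\to k$. We get a homomorphism $\cR\to\cO(\hG)$, which is graded when $\cO(\hG)=\bigoplus V^*\otimes V$ is graded through the factors $V^*$. Its kernel is a proper stable ideal, hence lies in $\fm$. So $Y$ is determined by the image. By Proposition \ref{compare}, the image is the same in both settings.
\end{proof}

Evaluating this homomorphism at $1\in\hG$ gives a point $y_0\in\Spec\cR$. It is defined by the maps $R(V)\to H^*(\Gr_G,S_V)^*$, which respect the grading and the Galois action. By \eqref{galois},
\begin{equation}\label{base}
y_0\text{ is fixed by all }(2\rho(z),z)\in\hG\times\Gm\text{ and all }2\rho(|w|^{-1/2})\rtimes w\in{}^LG .
\end{equation}

\section{Factorization of parameters}\label{sec6}

\subsection{Periods of Hecke translates}

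Let $f:\Bun_H\to\Bun_G$ be the natural map. For $A\in D(\Bun_G)$, define its space of periods by
\[
\cP(A)=\Hom^*(f^*A,k).
\]
Let $\epsilon:\Bun_H\times\Spd C\to BL^+H$ be the restriction of a bundle to the formal neighbourhood of the leg. Proper base change gives $T_{K_V}\epsilon^*=\epsilon^*t_V$. Restriction from modifications of $G$-bundles to modifications of $H$-bundles gives a natural map $f^*T_V\to T_{K_V}f^*$. For $a\in R(V)$ and $u\in\cP(A)$, let $a\cdot u\in\cP(T_VA)$ be the composite
\begin{equation}\label{action}
f^*T_VA\to T_{K_V}f^*A\xrightarrow{T_{K_V}(u)}T_{K_V}k=\epsilon^*t_Vk\xrightarrow{\epsilon^*a}k .
\end{equation}

\begin{lemma}\label{period}
The operation \eqref{action} is natural in $V$ and in $A$. It satisfies $1\cdot u=u$ and $a\cdot(b\cdot u)=(ab)\cdot u$. For $V\in\Rep(\hG\rtimes Q)$ and $w\in W_F$, we have
\begin{equation}\label{equiv}
(a\cdot u)\circ\gamma_V(w)^{-1}=(wa)\cdot u .
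\end{equation}
\end{lemma}

\begin{proof}
Naturality and the unit property are clear. For associativity, consider the two maps
\[
f^*T_VT_{V'}\to T_{K_V}f^*T_{V'}\to T_{K_V}T_{K_{V'}}f^*,\qquad
f^*T_{V\otimes V'}\to T_{K_{V\otimes V'}}f^*\to T_{K_V}T_{K_{V'}}f^* .
\]
Both are restriction from chains of two modifications of $G$-bundles to chains of two modifications of $H$-bundles. So they are equal. Composing them with $u$, $b$ and $a$ gives $a\cdot(b\cdot u)$ and $(ab)\cdot u$ respectively.

The object $A$ lives on $\Bun_G$ and the morphism $u$ lives on $\Bun_H$; neither involves the leg. So the map $f^*T_VA\to\epsilon^*t_Vk$ in \eqref{action} is defined on $\Bun_H\times\Div^1$. Over $\Spd C$ it therefore induces a $W_F$-equivariant map $R(V)\to\cP(T_VA)$. By the definition of $\gamma_V$, the element $w$ acts on the target by composition with $\gamma_V(w)^{-1}$. This is \eqref{equiv}.
\end{proof}

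\subsection{A fixed point of the universal parameter}

Let $\underline w\in W_F^n$, and let $\psi$ be an invariant function as in subsection \ref{sec4.2}. We say that $(\psi,\underline w)$ is \emph{null} if $\psi(g_1,\dots,g_n)=0$ whenever the elements $g_i\in\hG\rtimes w_i\subset{}^LG$ have a common fixed point in $Y$.

\begin{proposition}\label{key}
If $(\psi,\underline w)$ is null, then $z(\psi,\underline w)$ acts by zero on $\cP(A)$ for every $A\in D(\Bun_G)$.
\end{proposition}

\begin{proof}
Let $\cN$ be the rational $\hG$-module defined by
\[
\Hom_{\hG}(V',\cN)=\cP(T_{V'}A),\qquad V'\in\Rep(\hG).
\]
Thus $\cN^{\hG}=\cP(A)$, and we may assume $\cN\neq0$. By Lemma \ref{period}, $\cN$ is an $\cR$-module.

Let $V\in\Rep(\hG\rtimes Q)$ and $w\in W_F$. Composition with $\gamma_V(w)^{-1}$ is an automorphism of
\[
\cP(T_VT_{V'}A)=\Hom_{\hG}(V',V^*\otimes\cN)
\]
which is natural in $V'$. It therefore comes from an automorphism $\Phi_{V^*}(w)$ of $V^*\otimes\cN$. We regard this automorphism as a matrix with entries in $\End_k(\cN)$. Let $\cE\subset\End_k(\cN)$ be the algebra generated by all these entries and by the image of $\cR$.

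We claim that $\cE$ is commutative. Consider
\[
\cP(T_{V_1}T_{V_2}T_{V'}A)=\Hom_{\hG}(V',V_1^*\otimes V_2^*\otimes\cN).
\]
The operator $\gamma_{V_1}(w_1)^{-1}$ acts here through $\Phi_{V_1^*}(w_1)$ on the first and third factors. By Proposition \ref{hecke} (ii), the operator $\gamma_{V_2}(w_2)^{-1}$ acts through $\Phi_{V_2^*}(w_2)$ on the second and third factors. The two operators commute, so the entries of the two matrices commute. Next, apply the naturality of \eqref{action} to the automorphism $\gamma_{V_2}(w_2)^{-1}$ of the object $T_{V_2}T_{V'}A$. It shows that the entries of $\Phi_{V_2^*}(w_2)$ commute with $\cR$. Since $\cR$ is commutative, the claim follows.

By Proposition \ref{hecke} (i) and (iii) and Tannakian duality, the matrices $\Phi_{V^*}(w)$ come from an element
\[
\Phi(w)\in\hG(\cE)\rtimes w .
\]
By its definition, $z(\psi,\underline w)$ acts on $\cN^{\hG}$ as the element $\psi(\Phi(w_1),\dots,\Phi(w_n))$ of $\cE$.

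The action of $\cR$ is a point $m\in(\Spec\cR)(\cE)$. We show that every $\Phi(w)$ fixes $m$. View $a\in R(V)$ as a $\hG$-equivariant morphism $\Spec\cR\to V^*$. The operation $u\mapsto a\cdot u$ is induced by the map $\cN\to V^*\otimes\cN$ of multiplication by $a(m)$. So \eqref{equiv}, applied to all the objects $T_{V'}A$, gives
\[
\Phi(w)\,a(m)=(wa)(m).
\]
On the other hand, since $a$ is $\hG$-equivariant,
\[
(wa)(m)=w\,a(w^{-1}m)=\Phi(w)\,a(\Phi(w)^{-1}m).
\]
Thus $a(m)=a(\Phi(w)^{-1}m)$ for all $V$ and $a$. The components of these morphisms $a$ span $\cR$. Hence $\Phi(w)m=m$.

Lemma \ref{luna} gives an ${}^LG$-equivariant morphism $\Spec\cR\to Y$. Let $y\in Y(\cE)$ be the image of $m$. Then $(\Phi(w_1),\dots,\Phi(w_n),y)$ is an $\cE$-point of the scheme
\[
\{(g_1,\dots,g_n,y'):g_i\in\hG\rtimes w_i,\ y'\in Y,\ g_iy'=y'\}.
\]
This scheme is smooth, because $\hG$ is transitive on $Y$. By assumption $\psi$ vanishes at its $k$-points, so $\psi$ vanishes on the scheme. Therefore $\psi(\Phi(w_1),\dots,\Phi(w_n))=0$.
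\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proposition}\label{kill}
If $(\psi,\underline w)$ is null, then $z=z(\psi,\underline w)$ acts by zero on the smooth representation $C^\inf{X(F)}$.
\end{proposition}

\begin{proof}
Let $K\subset G(F)$ be an open pro-$p$ subgroup. Let $A$ be the extension by zero, from $\Bun_G^1$ to $\Bun_G$, of the $\ell$-adic completion of $\Lambda[G(F)/K]$. Let $x\in X(F)$ have stabilizer $H_x$.

The point $x$ gives an $H$-torsor over $F$ whose induced $G$-torsor is trivial. Its pullback to the curve is a semistable $H$-bundle with automorphism group $H_x(F)$. The open substack $f^{-1}(\Bun_G^1)$ consists of bundles with trivial Newton point, so it lies in the semistable locus. Hence $BH_x(F)$ is an open and closed substack of it. The complex $f^*A$ is extended by zero from $f^{-1}(\Bun^1_G)$. It follows that
\[
\Hom_{H_x(F)}(\Lambda[G(F)/K],\Lambda)\otimes_\Lambda k
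\]
is a direct summand of $\cP(A)$, compatibly with $z$.

By Proposition \ref{key}, $z$ kills the characteristic function of each double coset $H_x(F)gK$. Every $K$-invariant function on $X(F)$ is a locally finite linear combination of such functions, for various $x$ and $g$. On $K$-invariant vectors, $z$ acts through a compactly supported element of the Hecke algebra. So $z$ kills $C^\infty(X(F))^K$ for every $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The Bernstein centre acts on $\Ext^i_{G(F)}(\pi,C^\infty(X(F)))$ in the same way through either argument. By Proposition \ref{kill} and \eqref{exc}, we get
\[
\psi(\varphi_\pi(w_1),\dots,\varphi_\pi(w_n))=0
\]
for every null pair $(\psi,\underline w)$.

The image of $\varphi_\pi(W_F)$ in $\bb{G}$ is generated by a finite normal subgroup and a semisimple element. So it is finitely generated, and its Zariski closure is reductive. Choose $w_1,\dots,w_n$ whose images $g_1,\dots,g_n\in\bb{G}$ generate it. Take an invariant function on $\bb{G}^n$ which vanishes on the set $\mathcal{Z}$ of Lemma \ref{vinberg}, and set its $\Gm$-coordinates equal to $|w_i|^{-1/2}$. The result is a function $\psi$ with $(\psi,\underline w)$ null. By Lemma \ref{vinberg}, the $g_i$ have a common fixed point in $Y$. Since $\hG$ is transitive on $Y$, a conjugate of $\varphi_\pi$ takes values in ${}^LX$.
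\end{proof}

\begin{remark}
Proposition \ref{kill} shows that the conclusion also holds for every $\pi$ in the support of $L^2(X(F))$. It shows too that the results do not depend on the order of $p_1$ and $p_2$. Exchanging them replaces $\varphi_\pi$ by the parameter of the contragredient. An element of the Bernstein centre kills $C^\infty(X(F))$ if and only if it kills $C_c^\infty(X(F))$, so this annihilator is stable under the contragredient involution.
\end{remark}

\section{Spherical varieties and tempered pairs}\label{sec7}

By Lemma \ref{sameY}, the group $\hG_X$ can be computed in the complex setting. We work there until further notice.

Following \cite{GN}, let $Z$ be the ind-stack of $G$-bundles on $\bb{P}^1$ with a reduction to $H$ away from a marked point of $\bb{A}^1$. Since $X$ is affine, $\Bun_H$ is a closed substack of $Z$. Let $\delta$ be the constant perverse sheaf on $\Bun_H$. Hecke modifications at the marked point define functors $T_V$ on $Z$. They are given by projective morphisms, so the decomposition theorem and the relative hard Lefschetz theorem apply to $T_V\delta$.

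The fibre of the Hecke correspondence over a point of $\Bun_H$ meets the support of $\delta$ in $\Gr_H$. Hence the restriction of $T_V\delta$ to $\Bun_H$ is the pullback of $t_Vk$, up to the shift defining $\delta$. An element $a\in R^n(V)$ therefore gives a morphism
\begin{equation}\label{global}
T_V\delta\to\delta[n].
\end{equation}
The product in $\cR$ corresponds to composition. Using the coordinate of $\bb{A}^1$, we may let the marked point vary, and we may use several marked points.

\subsection{Spherical varieties}

We use the main theorem of Gaitsgory and Nadler in the following form.

\begin{theorem}[\cite{GN}]\label{GN}
Let $X$ be spherical, and put $\Conv(V)=\bigoplus_n{}^pH^n(T_V\delta)$. The direct summands of these perverse sheaves, with their equivariance under generic Hecke modifications, form a semisimple tensor category $\mathcal{Q}$ with unit $\delta$. The tensor product is fusion: one forms the external product at two distinct points, extends it across the diagonal, and restricts. The Hecke functors at two points make $\Conv$ a tensor functor. There are a connected reductive subgroup $\hG_{\mathrm{GN}}\subset\hG$ with maximal torus $\hA_X$ and an equivalence $\mathcal{Q}\cong\Rep(\hG_{\mathrm{GN}})$ under which $\Conv$ becomes restriction.
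\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2} (i)]
Apply perverse cohomology to \eqref{global}. The resulting morphism is compatible with generic Hecke modifications, since $a$ depends only on the formal neighbourhood of the marked point. We get maps
\begin{equation}\label{toGN}
R(V)\to\Hom_{\mathcal{Q}}(\Conv(V),\delta)=\Hom_{\hG}\big(V,\cO(\hG/\hG_{\mathrm{GN}})\big),
\end{equation}
which are graded when the middle term is graded by perverse degree.

These maps are surjective. By the decomposition theorem, a morphism ${}^pH^{-n}(T_V\delta)\to\delta$ lifts to a morphism $T_V\delta\to\delta[n]$. Its stalk at a point of $\Bun_H$ is a linear form on $H^{-n}(\Gr_H,K_V)$. By freeness this form comes from some $a\in R^n(V)$. The image of $a$ agrees with the given morphism at that point. Since $\delta$ is simple in $\mathcal{Q}$, the two are equal.

The maps \eqref{toGN} are also multiplicative. Let $a\in R(V)$ and $b\in R(V')$, and apply them at two independent points. This gives a morphism $T_VT_{V'}\delta\to\delta[*]$ over $\bb{A}^2$. Off the diagonal it is the external product of $a$ and $b$, and on the diagonal it is $ab$. Passing to perverse cohomology, we see that the image of $ab$ is the fusion of the images of $a$ and $b$.

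Thus $\cR$ has a $\hG$-equivariant quotient algebra $\cO(\hG/\hG_{\mathrm{GN}})$, with graded kernel. The quotient has no nonzero proper $\hG$-stable ideal. So the kernel is $\fm$, and $Y\cong\hG/\hG_{\mathrm{GN}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (ii)]
We return to the $p$-adic setting. Now $Q=1$ and $\bb{G}=\hG\times\Gm$. Let $B$ be a Borel subgroup, and let $\mathcal{X}$ be the lattice of weights of the rational $B$-eigenfunctions on $X$. We recall two consequences of the local structure theorem. First, $\mathcal{X}$ consists of characters of $L$. So it is fixed by the Weyl group of $L$ and is orthogonal to $\rho_L$. Second, $2\rho-2\rho_L\in\mathcal{X}$. Indeed, the stabilizer in $L$ of a suitable point of the open orbit is the common kernel of $\mathcal{X}$. It acts on the top exterior power of the tangent space by $\pm(2\rho-2\rho_L)$, and $X$ has an invariant volume form.

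Since $X$ is affine, there are regular $B$-eigenfunctions $f_1,\dots,f_r$ over $F$ whose weights $\chi_1,\dots,\chi_r$ span $\mathcal{X}\otimes\bb{Q}$. For $\mathrm{Re}(s_i)>0$, the function $g\mapsto\prod_i|f_i(gH)|^{s_i}$ is a nonzero continuous $H(F)$-invariant section of a line bundle on $B(F)\backslash G(F)$. Integration against it is a nonzero $H(F)$-invariant functional on the dual principal series. So this unramified principal series has an $X$-distinguished irreducible subquotient $\pi$.

The Satake parameter of $\pi$ is, up to inversion, $2\rho(q^{1/2})\prod_i\chi_i(q^{\pm s_i})$. The longest element of the Weyl group of $L$ fixes $\hA_X$ and inverts $2\rho_L$. Hence the image of $\varphi_\pi(\mathrm{Frob})$ in $\bb{G}$ is conjugate to an element of the torus
\[
\bb{T}=\{(a\cdot2\rho_L(z)^{-1},z):a\in\hA_X,\ z\in\Gm\}.
\]
For suitable $s_i$ this element generates a Zariski dense subgroup of $\bb{T}$. By Theorem \ref{main1}, the torus $\bb{T}$ fixes a point $y\in Y$. We use this point in Definition \ref{defLX}.

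Then $\hG_X$ contains $\hA_X$ and is normalized by $2\rho_L$. By part (i) it is connected, and $\hA_X$ is a maximal torus. Let $(e_\beta,h_\beta,f_\beta)$ be the $\mathfrak{sl}_2$-triple of a root of $\hG_X$, and write $[\rho_L,e_\beta]=c\,e_\beta$. For the trace form of a faithful representation of $\hG$ we have
\[
c\,(e_\beta,f_\beta)=(\rho_L,h_\beta)=0,\qquad (e_\beta,f_\beta)\neq0.
\]
So $c=0$, and $2\rho_L$ centralizes $\hG_X$. The stabilizer of $y$ in $\bb{G}$ is $\hG_X\cdot\bb{T}$. By Proposition \ref{algebra} (ii),
\[
{}^LX=\{g\cdot2\rho_L(|w|^{1/2})\rtimes w:g\in\hG_X,\ w\in W_F\}.
\]
The assertion now follows from Theorem \ref{main1}.
\end{proof}

\subsection{Tempered pairs}

This subsection does not use Theorem \ref{GN}.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $V$ be irreducible. The stalks of $K_V$ along $\Gr_H^\lambda$ lie in degrees at most $-d_G(\lambda)$. This degree occurs exactly when $V=V(\lambda)$, and then with multiplicity one. So $\Gr_H^\lambda$ contributes to $H^*(\Gr_H,K_V)$ in degrees at most $2d_H(\lambda)-d_G(\lambda)\le0$. It follows that $\cR^n=0$ for $n<0$. Moreover, $R^0(V)$ has a basis indexed by the critical $\lambda$ with $V(\lambda)=V$, and the basis maps to the classes $[\Gr_H^\lambda]\in V^*$. In particular
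\[
\cR^0\cong\bigoplus_{\lambda\text{ critical}}V(\lambda).
\]
The ideal $\cR^{>0}$ lies in $\fm$, so $\cR^0\to\cO(Y)$ is surjective.

We show that this map is injective. By Lemma \ref{sameY} and a comparison of multiplicities, it suffices to do so in the complex setting. Write $\delta=\bigoplus_c\delta_c$ according to the components of $\Bun_H$, which are indexed by $\pi_1(H)$. The description of $T_V\delta|_{\Bun_H}$ shows that $\Hom(T_V\delta_c,\delta_{c'}[n])$ vanishes for $n<0$. For $n=0$ it is the part of $R^0(V)$ supported on the corresponding component of $\Gr_H$.

The functor $T_{V^*}$ is left and right adjoint to $T_V$. Hence $T_V\delta_c$ has no self-extensions of negative degree. It is a direct sum of shifted simple perverse sheaves. By the relative hard Lefschetz theorem, a summand which occurs with shift $n$ also occurs with shift $-n$. Therefore $T_V\delta_c$ is a semisimple perverse sheaf.

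The algebra $\cR$ is graded by $\pi_1(H)$, and the ideal $\fm$ is homogeneous by its uniqueness. Let $a\in R^0(V)$ be nonzero and homogeneous. It gives a nonzero morphism $T_V\delta_c\to\delta_{c'}$, which has a section. By adjunction, the section corresponds to a morphism $T_{V^*}\delta_{c'}\to\delta_c$, that is, to an element $b\in R^0(V^*)$. The restriction of $ab$ along $k\to V\otimes V^*$ equals $1$. So the image of $a:V\to\cR$ is not contained in $\fm$. This proves that $\cR^0=\cO(Y)$.

We take for $y$ the restriction of $y_0$ to $\cR^0$. Its stabilizer in $\hG$ is the common stabilizer of the cycle classes. Since $\Gm$ acts trivially on $\cR^0$, the first part of \eqref{base} shows that
\begin{equation}\label{rhoin}
2\rho(\Gm)\subset\hG_X .
\end{equation}
The second part then shows that $1\rtimes w$ fixes $y$ for all $w\in W_F$. Hence ${}^LX=\hG_X\rtimes W_F$.
\end{proof}

\begin{example}
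Let $G=\mathrm{SO}_{2n+1}$, and let $H$ be $\mathrm{GL}_n$ or a unitary group in $n$ variables. For a cocharacter $\lambda=(\lambda_1,\dots,\lambda_n)$ of $H$, let $n_j^\pm$ be the number of $i$ with $\pm\lambda_i\ge j$. Then
\[
d_G(\lambda)-2d_H(\lambda)=\frac12\sum_{i,i'}\big(|\lambda_i+\lambda_{i'}|-|\lambda_i-\lambda_{i'}|\big)=\sum_{j\ge1}(n_j^+-n_j^-)^2 .
\]
So the pair is tempered. With $m=\lfloor n/2\rfloor$, the algebra $\cO(\hG/\hG_X)$ is multiplicity free with highest weights $(a_1,a_1,\dots,a_m,a_m)$, followed by a zero if $n$ is odd. A smooth affine spherical variety is determined by its highest weights \cite{Lo}. Hence $\hG_X=\mathrm{Sp}_{2m}\times\mathrm{Sp}_{2n-2m}\subset\mathrm{Sp}_{2n}$. The parameter of every distinguished representation is thus a sum of two symplectic parameters, of dimensions $2m$ and $2n-2m$.
\end{example}

\section{Galois pairs}\label{sec8}

Let $E/F$ be a quadratic extension, and let $G=\mathrm{Res}_{E/F}H_E\supset H$. Then $\hG=\hH\times\hH$, and the elements $w\notin W_E$ exchange the two factors. In this section $2\rho$ and $\hT$ refer to $\hH$. Put $\zeta=2\rho(-1)\in Z(\hH)$, and let $\mathsf{C}$ be the pinned Chevalley involution of $\hH$. It commutes with $W_F$.

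\begin{proposition}\label{graph}
We have $\hG_X=\{(g,c(g)):g\in\hH\}$ and ${}^LX=\hG_X\rtimes W_F$. Here $c=\Ad(t)\circ\mathsf{C}$, for an element $t\in\hT\cap\hH_{\mathrm{der}}$ which is fixed by $W_F$ and satisfies $t\,\mathsf{C}(t)=\zeta$.
\end{proposition}

\begin{proof}
Over $C$, the subspace $\Gr_H\subset\Gr_G=\Gr_H\times\Gr_H$ is the diagonal. So the pair is tempered and every dominant $\lambda$ is critical. The corresponding cycle class is the intersection pairing $b_V$ on the intersection cohomology $V=V(\lambda)$ of a Schubert variety of $H$. It is nondegenerate. It is symmetric, because the unshifted intersection cohomology lies in even degrees. By Theorem \ref{main3}, the group $\hG_X$ is the common stabilizer of the forms $b_V$, and ${}^LX=\hG_X\rtimes W_F$.

For $g\in\hH$ and irreducible $V$, define an operator $c(g)_V$ by
\[
b_V(gx,c(g)_Vx')=b_V(x,x').
\]
Extend it to all $V$ by functoriality. Every bilinear form coming from $\cR^0$ is then invariant under $(g,c(g))$. Since $\cR^0$ is an algebra, this applies to the nondegenerate form $b_V\otimes b_{V'}$ on $V\otimes V'$. Hence $c(g)_{V\otimes V'}=c(g)_V\otimes c(g)_{V'}$, and $c(g)\in\hH$. So $\hG_X$ is the graph of an automorphism $c$.

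The automorphism $c$ is an involution, since the forms $b_V$ are symmetric. It commutes with $W_F$, since $\hG_X$ is $W_F$-stable. By \eqref{rhoin} it fixes $2\rho$, so it preserves $\hT$ and the positive roots. It carries each $V$ to $V^*$, so it agrees with $\mathsf{C}$ on $\hT$. Thus $c$ differs from $\mathsf{C}$ by a $W_F$-fixed element of the adjoint torus. The Galois group permutes the simple roots, so the group of such elements is connected. Hence this element lifts to a $W_F$-fixed $t\in\hT\cap\hH_{\mathrm{der}}$. The element $t\,\mathsf{C}(t)$ is central, because $c^2=1$.

The form $b'(x,x')=b_V(x,tx')$ is invariant under the pairs $(g,\mathsf{C}(g))$. Since $b_V$ is symmetric,
\[
b'(x',x)=b_V(tx,x')=b_V(x,c(t)^{-1}x')=b'\big(x,(t\,\mathsf{C}(t))^{-1}x'\big).
\]
On the other hand, $\mathsf{C}$ fixes the principal $\mathrm{SL}_2$. So $b'$ is $\mathrm{SL}_2$-invariant, and it is nondegenerate on the irreducible $\mathrm{SL}_2$-summand generated by the highest weight vector. Its sign is therefore the scalar by which $\zeta$ acts on $V$. Thus $t\,\mathsf{C}(t)$ and $\zeta$ act in the same way on every irreducible $V$, and they are equal.
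\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $H_1$ be the central extension of $H$ by $\Gm$ with dual group
\[
\hH_1=(\hH\times\Gm)/\langle(\zeta,-1)\rangle;
\]
see \cite[Section 5.3]{BG}. Let $\nu:H_1\to\Gm$ be the character dual to the inclusion $\Gm\subset\hH_1$. In $\hH_1$ we have $\zeta=-1$. So the pullback of $\omega_H$ to $H_1(F)$ is $\omega_{E/F}\circ\nu$.

Choose a character $\mu$ of $E^\times$ extending $\omega_{E/F}$. Fix $s\in W_F\setminus W_E$. As a character of $W_E$, $\mu$ satisfies
\begin{equation}\label{mu}
\mu(sws^{-1})=\mu(w)^{-1},\qquad\mu(s^2)=-1 .
\end{equation}
The representation $\pi\otimes(\mu\circ\nu)$ of $H_1(E)$ is irreducible and has a nonzero $H_1(F)$-invariant functional. Write $\varphi_\pi(w)=\varphi(w)\rtimes w$. The parameter of this representation is then given by the cocycle $\varphi\mu$.

Apply Theorem \ref{main1} and Proposition \ref{graph} to $H_1$, and project to the first factor of $\hH_1\times\hH_1$. We find that $\varphi\mu$ extends to a cocycle $W_F\to\hH_1$, where the action of each $w\notin W_E$ is composed with $c$. Write the value of the extension at $s$ as $gu$, with $g\in\hH$ and $u\in\Gm$. The involution $c$ inverts $\Gm$. So by \eqref{mu}, the cocycle relations become
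\[
\varphi(sws^{-1})=g\cdot cs(\varphi(w))\cdot(sws^{-1})(g)^{-1},\qquad
\zeta\,\varphi(s^2)=g\cdot cs(g).
\]
Put $g'=gt$. Since $t$ is fixed by $W_F$ and $t\,\mathsf{C}(t)=\zeta$, we obtain
\[
\varphi(sws^{-1})=g'\cdot\mathsf{C}s(\varphi(w))\cdot(sws^{-1})(g')^{-1},\qquad
\varphi(s^2)=g'\cdot\mathsf{C}s(g').
\]
These relations say that $s\mapsto g'\rtimes s$ extends $\varphi_\pi$ to a homomorphism $W_F\to{}^LH^{\mathrm{op}}$.
\end{proof}

\end{document}
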